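\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thmAB}{Theorem}
\renewcommand{\thethmAB}{\Alph{thmAB}}
\newtheorem{corAB}[thmAB]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conj}{Bounded isometry conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\GW}{\operatorname{GW}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\pt}{\mathrm{pt}}
\numberwithin{equation}{section}

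\title[The bounded isometry conjecture]
{A counterexample to the bounded isometry conjecture for Hofer's metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every even dimension from eight on we construct a closed symplectic
manifold and a symplectic diffeomorphism of it, symplectically isotopic to
the identity but not Hamiltonian, whose commutators with all Hamiltonian
diffeomorphisms have uniformly bounded Hofer norm. This disproves the
bounded isometry conjecture of Lalonde and Polterovich. The construction
rests on a fibered Dehn twist that can be concentrated near an isotropic
two-sphere, and on a vanishing result for Gromov--Witten invariants of
Hamiltonian fibrations.
\end{abstract}
\maketitle

\section{Introduction}

We begin with Theorem \ref{thm:A}, which says that a certain fibered Dehn
twist is not Hamiltonian, although it can be supported as close as one likes
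to an isotropic two-sphere. If the twist were Hamiltonian, it would produce a
Hamiltonian fibration over $S^2$ whose fibers contain an explicit family of
holomorphic spheres. An algebraic argument, Proposition \ref{prop:vanish},
shows that there is no such fibration. On the other hand, Hofer's metric can
hardly distinguish the twist from the identity. See Proposition
\ref{prop:bounded}. Passing to a mapping torus puts the twist in the identity
component of the symplectomorphism group. This gives the main result, Theorem
\ref{thm:B}: the bounded isometry conjecture of Lalonde and Polterovich
\cite{LP} is false in every dimension at least eight. See also Corollaries
\ref{cor:C} and \ref{cor:D}.

Near the identity Hofer's geometry is well understood. A $C^1$-small
symplectic diffeomorphism is described by a closed one-form, and when the
form is exact the oscillation of its primitive is the Hofer norm. This is due
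to Bialy and Polterovich \cite{BP}, Lalonde and McDuff \cite{LM2} and McDuff
\cite{Mc02}, with extensions by Oh \cite{Oh} and Spaeth \cite{Sp}. The
bounded isometry conjecture, from 1997, concerns the large scale. It predicts
that Hofer's metric recognizes the Hamiltonian diffeomorphisms among those
symplectically isotopic to the identity. Lalonde and Polterovich \cite{LP}
prove it for surfaces and for products of surfaces of positive genus. Lalonde
and Pestieau \cite{LPe} and Campos-Apanco and Pedroza \cite{CP} treat further
products, and Han \cite{Han} the Kodaira--Thurston manifold and the
four-torus. To our knowledge no counterexample was known.

\subsection{Statement of Theorem \ref{thm:A}}

Closed manifolds are connected, and cohomology has real coefficients unless
others are indicated. The Hamiltonian vector field of $H$ is defined by
$\iota_{X_H}\om=dH$.

Fix $n\geq 3$. In Section \ref{sec:A} we describe a Liouville manifold
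$(V,\lambda)$ of dimension $2n$, modeled on the complement of a smooth
divisor of bidegree $(1,1)$ in $\CP^1\times\CP^{n-1}$. Its skeleton is an
isotropic two-sphere $S$ with $c_1(V)[S]=2-n$. It carries a continuous
function $r:V\to[0,\infty)$, smooth away from $S=r^{-1}(0)$, whose
Hamiltonian flow on $V\setminus S$ is $1$-periodic. The sets
$$V(s)=\{r\leq s\},\qquad s>0,$$
form a basis of compact neighborhoods of $S$.

An \emph{$s$-profile} is a smooth function $h:[0,\infty)\to\R$ with
$0\leq h'\leq 1$, such that $h'=0$ near $0$ and $h'=1$ near $[s,\infty)$. The
time-one map $\theta_h$ of the Hamiltonian $h(r)$ is the identity wherever
$h'(r)\in\{0,1\}$. So it is supported in the interior of $V(s)$. This map is
the \emph{fibered Dehn twist} of $V$; compare \cite{CDK}. The maps $\theta_h$
commute with each other. If $h$ and $\tilde h$ are $s$-profiles, then
\begin{equation}\label{eq:profiles}
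\theta_h\theta_{\tilde h}^{-1}\ \text{ is generated by }\ (h-\tilde h)(r),
\qquad \osc(h-\tilde h)\leq s,
\end{equation}
and this Hamiltonian is constant near $\{r\geq s\}$.

Now let $(Q,\om_Q)$ be a closed symplectic manifold, possibly a point.
Suppose that $V(s)\times Q$, with the product form, is symplectically
embedded with codimension zero in a closed symplectic manifold $(M,\om)$. For
an $s$-profile $h$ we write $\Theta_h$ for the map $\theta_h\times\id_Q$,
extended to $M$ by the identity.

\begin{thmAB}\label{thm:A}
Suppose that $\om$ vanishes on $\pi_2(M)$ and that there is a class
$D\in H^2(M)$ such that
\begin{enumerate}
\item $D^2=0$,
\item $D$ does not vanish on the sphere $S\times\{\pt\}$, and
\item multiplication by $D$ is injective on $H^1(M)$.
\end{enumerate}
Then $\Theta_h^j$ is not Hamiltonian for any integer $j\neq 0$.
\end{thmAB}

For $n=2$ the same model is $T^*S^2$, the sphere $S$ is Lagrangian, and
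$\theta_h$ is the square of a Dehn twist. The idea of detecting that map by a
family of complex surfaces in which a rational curve of zero area appears is
due to Kronheimer \cite{Kr} and Seidel \cite{Se08}, and goes back to McDuff's
examples \cite{Mc87}. We carry it out for $n\geq3$, where $V$ is subcritical
(see Biran and Jerby \cite{BJ}). Theorem \ref{thm:A} is proved in Section
\ref{sec:A}.

\subsection{Theorem \ref{thm:B} and its consequences}

Let $(M,\om)$ be a closed symplectic manifold. Write $\Ham(M)$ for its
Hamiltonian group and $\Symp_0(M)$ for the identity component of its
symplectomorphism group. The Hofer norm of $f\in\Ham(M)$ is
$$\|f\|=\inf\int_0^1\osc H_t\,dt,\qquad \osc H_t=\max H_t-\min H_t,$$
the infimum being over all Hamiltonians with time-one map $f$. By Hofer
\cite{Ho} and Lalonde and McDuff \cite{LM1}, the formula $d(f,g)=\|fg^{-1}\|$
defines a bi-invariant metric. Every symplectic diffeomorphism $\phi$ acts on
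$\Ham(M)$ by conjugation, and this action is an isometry. Following
\cite{LP}, put
$$R(\phi)=\sup_{f\in\Ham(M)}d(\phi f\phi^{-1},f)\ \in[0,\infty],$$
and call $\phi$ \emph{bounded} if $R(\phi)<\infty$. One has
\begin{equation}\label{eq:R}
R(\phi^{-1})=R(\phi),\qquad R(\phi\phi')\leq R(\phi)+R(\phi'),\qquad
R(g)\leq 2\|g\|
\end{equation}
for $g\in\Ham(M)$. So the bounded diffeomorphisms form a group containing
$\Ham(M)$.

\begin{conj}[Lalonde and Polterovich \cite{LP}]
On a closed symplectic manifold $M$, every bounded element of $\Symp_0(M)$ is
Hamiltonian.
\end{conj}

\begin{thmAB}\label{thm:B}
For every $n\geq3$ there are a closed symplectic manifold $(M,\om_M)$ of
dimension $2n+2$ and a smooth one-parameter subgroup $\{\psi^t\}_{t\in\R}$ of
$\Symp_0(M)$ such that
\begin{enumerate}
\item $\psi^t$ is Hamiltonian only for $t=0$, and
\item $\psi^t$ is bounded if and only if $t$ is an integer.
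\end{enumerate}
In particular the bounded isometry conjecture fails for $M$. The manifold $M$
is diffeomorphic to a complex projective manifold, and $\om_M$ vanishes on
$\pi_2(M)$ and is cohomologous to a K\"ahler form.
\end{thmAB}

The conjecture fails in a strong way. Not only is $\psi^1$ at bounded
distance from the identity as an isometry of $\Ham(M)$, it is a uniform limit
of inner automorphisms.

\begin{corAB}\label{cor:C}
Let $\psi=\psi^1$. There is a Hofer--Cauchy sequence $\phi_k\in\Ham(M)$ with
$$\sup_{f\in\Ham(M)}d(\phi_kf\phi_k^{-1},\psi f\psi^{-1})\longrightarrow0.$$
Moreover $\phi_k=\psi$ outside a sequence of neighborhoods that shrink to a
four-dimensional submanifold of $M$.
\end{corAB}

If one does not ask for a symplectic isotopy to the identity, there are
examples in dimension six as well.

\begin{corAB}\label{cor:D}
For every $n\geq3$ there is a projective K\"ahler manifold of complex
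dimension $n$ with a bounded symplectic diffeomorphism that is smoothly
isotopic to the identity and has no Hamiltonian nonzero power. The twist
$\theta_h$ has infinite order in $\pi_0$ of the group of compactly supported
symplectomorphisms of $V$.
\end{corAB}

The proof of boundedness uses the flexibility of submanifolds that are
nowhere coisotropic. This was found by Laudenbach and Sikorav \cite{LS} and
developed in Hofer geometry by Usher \cite{Us}. Mapping tori are used to
control flux by Seidel \cite{Se14}. Our symplectically aspherical manifolds
are branched covers, in the manner of Gompf \cite{Go}.

\section{Hamiltonian fibrations}\label{sec:algebra}

McDuff \cite{Mc00} uses the Seidel representation and the splitting axiom to
study the cohomology ring of a Hamiltonian fibration over $S^2$. We recall
the facts we need and prove a vanishing result of the same kind, Proposition
\ref{prop:vanish}.

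Let $\pi:P\to S^2$ be a smooth bundle with closed fiber $M$, and let
$i:M\to P$ be the inclusion of a fiber. There is the exact Wang sequence
\begin{equation}\label{eq:wang}
H^k(P)\xrightarrow{\ i^*\ }H^k(M)\xrightarrow{\ \partial\ }H^{k-1}(M)
\xrightarrow{\ i_!\ }H^{k+1}(P)\xrightarrow{\ i^*\ }H^{k+1}(M),
\end{equation}
in which $\partial$ is a derivation. For $a\in H^*(M)$ and $w\in H^*(P)$ we
abbreviate $a\cup i^*w$ to $aw$, so that $(i_!a)\cup w=i_!(aw)$. Let $F=i_!1$
be the class dual to the fiber.

Suppose that $P$ has a symplectic form $\Om'$ and an $\Om'$-tame almost
complex structure $J$ for which $\pi$ is holomorphic. Then the fibers are
symplectic and $P$ is a Hamiltonian fibration \cite[Chapter 6]{MS}. We write
$\GW_B(w_1,\dots,w_k)$ for the genus zero Gromov--Witten invariants of $P$ in
the class $B\in H_2(P;\Z)$, as constructed in \cite{FO,LT}. They are obtained
by integrating over a virtual class on the space of stable $J$-holomorphic
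maps. In particular, an invariant vanishes if one of its insertions is zero
near the images of all these maps. If all the maps are regular and have no
automorphisms, the virtual class is the ordinary fundamental class.

Let $\Lambda$ be the field of series $\sum c_kT^{\lambda_k}$ with
$c_k,\lambda_k\in\R$ and $\lambda_k\to\infty$. For $d\in\Z$ set
$$\langle w_1,\dots,w_k\rangle_d=\sum_{F\cdot B=d}
\GW_B(w_1,\dots,w_k)\,T^{\Om'(B)} .$$
This is zero for $d<0$, because $\pi$ is holomorphic. In the rest of this
section all classes have even degree and coefficients in $\Lambda$, so that
the brackets are symmetric. Virtual dimensions are even, and therefore odd
classes never contribute below. We use the following standard properties.

\begin{enumerate}
\item[(GW1)] $\GW_0(w_1,w_2,w_3)=\int_Pw_1w_2w_3$, and $\GW_0$ vanishes on
four or more insertions.
\item[(GW2)] (Divisor axiom.)
$\langle F,w_1,w_2,w_3\rangle_1=\langle w_1,w_2,w_3\rangle_1$.
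\item[(GW3)] (WDVV equation.) Let $\{e_\nu\}$ and $\{e^\nu\}$ be dual bases,
and let $W$ be a list of classes. The sum
$$\sum_{d'+d''=1}\ \sum_{W'\sqcup W''=W}\ \sum_\nu
\langle w_1,w_2,W',e_\nu\rangle_{d'}\,\langle e^\nu,w_3,w_4,W''\rangle_{d''}$$
does not change when $w_2$ and $w_3$ are exchanged.
\item[(GW4)] (Seidel isomorphism.) Put $[w,w']=\langle F,w,w'\rangle_1$. The
pairing $(a,a')\mapsto[i_!a,i_!a']$ on $H^{\mathrm{even}}(M;\Lambda)$ is
non-degenerate.
\end{enumerate}

Property (GW4) says that the Seidel map of $P$ is invertible. It is due to
Seidel \cite{Se97} and to Lalonde, McDuff and Polterovich \cite{LMP}, and for
arbitrary closed $M$ to McDuff \cite{Mc00}.

\begin{prop}\label{prop:vanish}
Suppose there is a closed set $K\subset P$, disjoint from some fiber, that
contains every non-constant $J$-holomorphic sphere lying in a fiber. Let
$x,y,z\in H^{\mathrm{even}}(P)$ satisfy
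$$i^*(xy)=i^*(yz)=i^*(zx)=0.$$
Then $\langle x,y,z\rangle_0=0$.
\end{prop}

\begin{proof}
A non-constant stable map in a class $B$ with $F\cdot B=0$ lies in a fiber,
hence in $K$. A class $i_!a$ is zero near $K$. With (GW1) this gives
\begin{equation}\label{eq:degzero}
\langle i_!a,w,w'\rangle_0=\int_M aww',\qquad
\langle i_!a,w,w',w''\rangle_0=0.
\end{equation}
Define a product by $\int_P(w\circ w')\,w''=\langle w,w',w''\rangle_0$. The
first half of (\ref{eq:degzero}) says that
\begin{equation}\label{eq:circ}
i_!a\circ w=i_!(aw),\qquad i^*(w\circ w')=i^*(ww').
\end{equation}
In particular $F\circ w=Fw$ and $i_!a\circ F=0$.

Apply (GW3) to $(w_1,w_2,w_3,w_4)=(i_!a,w',F,F)$ with $W=(w)$. Both before
and after the exchange, each of the two pairs contains a class in the image
of $i_!$. So by (\ref{eq:degzero}) the terms in which $w$ lies in the factor
of degree zero all vanish. By (\ref{eq:circ}) what remains is
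$$\langle i_!(aw'),F,F,w\rangle_1=\langle i_!a,F,w,Fw'\rangle_1 .$$
By (GW2) this means
\begin{equation}\label{eq:collide}
\langle i_!a,Fw',w\rangle_1=[i_!(aw'),w].
\end{equation}

Next apply (GW3) to $(i_!a,F,x,y)$ with $W$ empty. The result is
$$\langle i_!a,F,x\circ y\rangle_1
=\langle i_!(ax),F,y\rangle_1+\langle i_!a,x,Fy\rangle_1,$$
and by (\ref{eq:collide}) it can be written
\begin{equation}\label{eq:leibniz}
[i_!a,x\circ y]=[i_!(ax),y]+[i_!(ay),x].
\end{equation}

Since $i^*(x\circ y)=i^*(xy)=0$, the Wang sequence gives a class $p$ with
$x\circ y=i_!p$. By (GW4) there is a class $e$ such that
$[i_!e,i_!a']=\int_Ma'$ for all $a'$. Take $a=ez$ in (\ref{eq:leibniz}). The
right hand side vanishes because $i^*(zx)=i^*(zy)=0$. Using
(\ref{eq:collide}) twice, the left hand side is
$$[i_!(ez),i_!p]=\langle i_!e,Fz,i_!p\rangle_1=[i_!(pz),i_!e]
=\int_Mpz=\int_P(x\circ y)\,z .$$
The last integral is $\langle x,y,z\rangle_0$.
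\end{proof}

\section{The Proof of Theorem \ref{thm:A}}\label{sec:A}

We first construct $V$ as one member of a family over a disk. Let
$$\X=\{(\ell,Z)\ :\ \ell\in\CP^1,\ Z\text{ a complex $2\times n$ matrix with
columns in }\ell\}.$$
This is the total space of $\OO(-1)^{\oplus n}$ over $\CP^1$. Denote its
complex structure by $J_0$ and its zero section by $C$. Consider the
functions
$$\tr(\ell,Z)=Z_{11}+Z_{22},\qquad \rho(\ell,Z)=\pi|Z|^2 .$$
If the unit vector $x$ spans $\ell$ and the columns of $Z$ are
$y_1x,\dots,y_nx$, then $\tr=x_1y_1+x_2y_2$ and $|Z|=|y|$. Thus $\tr$
restricts to a linear functional of norm one on each fiber of $\X\to\CP^1$.
In particular it is a holomorphic submersion. The function $\rho$ is proper.

Let $\lambda=-\frac1{4\pi}d\rho\circ J_0$. This is the pullback of the radial
primitive of the standard symplectic form on the space of matrices. Hence
\begin{equation}\label{eq:semipos}
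d\lambda(v,J_0v)\geq0,\quad\text{with equality only if $v=0$ or $v\in TC$.}
\end{equation}
The circle action $\sigma_t(\ell,Z)=(\ell,e^{2\pi\sqrt{-1}\,t}Z)$ preserves
$\lambda$ and $\rho$ and multiplies $\tr$ by $e^{2\pi\sqrt{-1}\,t}$. The
value of $\lambda$ on its generator is $\rho$.

Choose a smooth function $\beta:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and
to $0$ on $[2,\infty)$. For $\delta>0$ let
$\Delta=\{\xi\in\C:|\xi|\leq\delta\}$, and put
$$V_\xi=\{p\in\X:\tr(p)=\xi\,\beta(\rho(p))\},\qquad
\Y=\{(p,\xi)\in\X\times\Delta:p\in V_\xi\}.$$
Where $\rho\leq1$ the $V_\xi$ are the level sets of $\tr$. Where $\rho\geq2$
they all coincide with $V_0$. Only $V_0$ meets $C$, and it contains $C$.

\begin{lemma}\label{lem:model}
For $\delta$ sufficiently small the following hold.
\begin{enumerate}
\item $\Y\to\Delta$ is a submersion, and $d\lambda$ is symplectic on each
$V_\xi\setminus C$.
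\item The Liouville vector field $L$ of $V=V_\delta$ is complete. It vanishes
along an isotropic sphere $S$, and $d\rho(L)>0$ on $V\setminus S$.
\item $S$ is a section of $\X\to\CP^1$, and $c_1(V)[S]=2-n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $V_0\setminus C$ is a smooth complex cone. On it $d\lambda$ is
K\"ahler, the Liouville field is radial, and $d\rho(L)=\rho$. In the compact
region $1\leq\rho\leq2$ the $V_\xi$ converge smoothly to $V_0$ as $\xi\to0$.
So for small $\delta$ assertion (1) and the inequality $d\rho(L)>0$ hold
wherever $\rho\geq1$. We also require $\pi\delta^2<1$.

In the region $\rho\leq1$ assertion (1) follows from (\ref{eq:semipos}).
There $V$ is the complex hypersurface $\{\tr=\delta\}$, and
$L=\frac1{4\pi}\nabla\rho$. This hypersurface meets each fiber of
$\X\to\CP^1$ in an affine hyperplane. On that hyperplane $\rho$ has exactly
one critical point, a minimum with value $\pi\delta^2$. These minima form a
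section $S$, which is therefore the critical set of $\rho$ on $V$. The form
$\lambda|_V$ vanishes at the points of $S$, so $S$ is isotropic. The field
$L$ is complete because it is radial at infinity. Finally, the normal bundle
of $V$ in $\X$ is trivial and $S$ is homologous to $C$ in $\X$. Hence
$c_1(V)[S]=c_1(\X)[C]=2-n$.
\end{proof}

We fix such a $\delta$. Every trajectory of $L$ in $V\setminus S$ crosses
$\{\rho=2\}$ exactly once. Define $r$ by the conditions $r=\rho$ on
$\{\rho\geq2\}$, $dr(L)=r$ on $V\setminus S$, and $r=0$ on $S$. The sets
$V(s)$ are the images of $\{\rho\leq2\}$ under the flow of $L$, so they form
a basis of compact neighborhoods of $S$. On $\{\rho\geq2\}$ the Hamiltonian
flow of $r$ is $\sigma_{-t}$. The flow of $L$ multiplies $d\lambda$ and $r$
by the same factor, so it preserves $X_r$. Thus the flow of $r$ is
$1$-periodic on all of $V\setminus S$, as stated in the introduction.

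The time-$t$ flow of $L$ carries $V(s)$ to $V(e^ts)$ and conjugates
$\theta_h$ to the twist with profile $e^th(e^{-t}r)$. After multiplying $\om$
and $\om_Q$ by a constant, we may therefore assume in this section that
$s=4$.

A closed two-form on a bundle, non-degenerate on the fibers, defines a
connection whose horizontal spaces are orthogonal to the fibers. This applies
to $d\lambda$ on $\Y$ over $\Delta\setminus\{0\}$.

\begin{lemma}\label{lem:holonomy}
The holonomy of $\Y$ around $\partial\Delta$ is $\theta_h\circ g$, where $g$
is generated by a Hamiltonian supported in the interior of $V(s)$. Moreover
$\theta_h$ is isotopic to the identity through diffeomorphisms supported in
the interior of $V(s)$.
\end{lemma}

\begin{proof}
Trivialize $\Y$ over $\partial\Delta$ by the map
$$V\times\R/\Z\to\Y,\qquad
(p,t)\mapsto(\sigma_tp,\ \delta e^{2\pi\sqrt{-1}\,t}).$$
The form $d\lambda$ pulls back to $d\lambda|_V+d\rho\wedge dt$, whose kernel
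is spanned by $\partial_t+X_\rho$. So the holonomy is the time-one map of the
Hamiltonian $\rho|_V$. Near $\{r\geq4\}$ this Hamiltonian differs from $h(r)$
by a constant, which proves the first assertion.

For the second, extend the connection from $\partial\Delta$ to a smooth
connection over $\Delta$ that is the product connection on $\{\rho\geq3\}$.
Contracting the loop $\partial\Delta$ gives an isotopy from the holonomy to
the identity.
\end{proof}

By conjugation with the flow of $L$, the second assertion holds for every
$s$.

Now suppose, contrary to Theorem \ref{thm:A}, that $\Theta_h^j$ is
Hamiltonian for some $j\neq0$. We may take $j\geq1$. We will build a
fibration that violates Proposition \ref{prop:vanish}.

\medskip
\noindent\emph{The fibration.}
Let $\DD$ be the closed unit disk and define
$$b:\DD\to\Delta,\qquad b(\zeta)=\delta\,\frac{2\zeta^j-1}{2-\zeta^j}.$$
This holomorphic map has $j$ simple zeros $\zeta_1,\dots,\zeta_j$. It
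satisfies $b(1)=\delta$ and restricts to a $j$-fold covering
$\partial\DD\to\partial\Delta$. Glue the two manifolds
$$\{(p,\zeta)\in\X\times\DD:p\in V_{b(\zeta)},\ \rho(p)<4\}\times Q
\qquad\text{and}\qquad \bigl(M\setminus(V(3)\times Q)\bigr)\times\DD$$
along their common part, where $3<\rho<4$. The result $P_+$ maps to $\DD$ by
a proper submersion. The forms $d\lambda+\om_Q$ on the first piece and $\om$
on the second fit together to a closed two-form $\Om$. The fiber over
$\zeta=1$ is $(M,\om)$. The form $\Om$ is non-degenerate on the fibers except
along
$$K=\bigcup_{k=1}^j\ C\times\{\zeta_k\}\times Q .$$

By Lemma \ref{lem:holonomy} the holonomy around $\partial\DD$ is $\Theta_h^j$
composed with a Hamiltonian diffeomorphism. So it is Hamiltonian. Correct the
parallel transport along $\partial\DD$ by a Hamiltonian isotopy from the
identity to the holonomy. This identifies the bundle over $\partial\DD$ with
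$M\times\R/\Z$ in such a way that
$$\Om=\om+d(G\,dt)$$
for some function $G$. Radial parallel transport extends the identification
over a collar of $\partial\DD$. The contraction of $\Om$ with the radial
field is then a multiple of $dt$. By Cartan's formula $\Om$ has the same
shape on the collar, with $G$ now depending on the radius as well. Attach the
product of $M$ with a second disk, and extend $G$ so that it vanishes near
the central fiber of that disk.

We obtain a bundle $\pi:P\to S^2$ with fiber $M$ and a closed two-form $\Om$
on $P$ that is non-degenerate on the fibers away from $K$. Since
$\om|_{\pi_2(M)}=0$, the integral of $\Om$ over every sphere in a fiber is
zero.

\medskip
\noindent\emph{The symplectic form.}
In the Wang sequence (\ref{eq:wang}) of $P$ we have
$0=\partial(D^2)=2D\cup\partial D$. Hypothesis (3) gives $\partial D=0$, so
$D$ extends to a class $\tilde D\in H^2(P)$.

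The first piece of $P_+$ is the product of $Q$ with a bundle over $\DD$ whose
fiber retracts onto $S$. The projection to $\CP^1$ has degree one on both $S$
and $C$. Hence all the spheres $C\times\{\zeta_k\}\times\{\pt\}$ represent
the class $A\in H_2(P;\Z)$ of $S\times\{\pt\}$. By hypothesis (2), after
changing the sign of $D$ if necessary,
$$c=\tilde D\cdot A>0.$$
On each component $C\times Q$ of $K$, the class $\tilde D$ is represented by
the sum of a positive area form on $C$ and a closed form on $Q$. So we may
choose a closed form $\eta$ on $P$, representing $\tilde D$, that is positive
on all the spheres $C\times\{\zeta_k\}\times\{\pt\}$.

Since the zeros of $b$ are simple, a neighborhood of each component of $K$ is
identified with a neighborhood of $C\times Q$ in $\X\times Q$, and there
$\pi=b^{-1}\circ\tr$. Fix an $\om_Q$-tame almost complex structure $J_Q$.
Near $K$ the structure $J_0\oplus J_Q$ makes $\pi$ holomorphic. By
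(\ref{eq:semipos}) it is tamed by $\Om$ on the vertical tangent bundle away
from $K$. Extend it to a complex structure on the whole vertical bundle that
is $\Om$-tame over $P\setminus K$. Then choose a horizontal distribution that
is invariant under $J_0\oplus J_Q$ near $K$, and lift the complex structure
of $S^2$ to it. This defines an almost complex structure $J$ on $P$, equal to
$J_0\oplus J_Q$ near $K$, for which $\pi$ is holomorphic. For vertical
$v\neq0$,
\begin{equation}\label{eq:null}
\Om(v,Jv)\geq0,\quad\text{with equality only if $v$ is tangent to some }
C\times\{\zeta_k\}\times\{\pt\}.
\end{equation}

Where equality holds, $\eta(v,Jv)>0$. By compactness, $\Om+\eps\eta$ tames
$J$ on the vertical bundle for small $\eps>0$. Fix such an $\eps$ and a
positive area form $\alpha$ on $S^2$. By compactness again,
$$\Om'=\Om+\eps\eta+\kappa\,\pi^*\alpha$$
tames $J$ on $P$ for large $\kappa$. We are now in the setting of Section
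\ref{sec:algebra}, and $\Om'(A)=\eps c>0$.

\medskip
\noindent\emph{The count.}
Let $u$ be a non-constant $J$-holomorphic sphere in a fiber. Its $\Om$-area
is zero. By (\ref{eq:null}), at every point where $du\neq0$ it is tangent to
one of the spheres $C\times\{\zeta_k\}\times\{\pt\}$. These points are dense,
so $u$ covers one of those spheres. Thus $K$ satisfies the hypothesis of
Proposition \ref{prop:vanish}, and the only classes that contribute to
$\langle\cdots\rangle_0$ are the multiples $kA$ with $k\geq0$.

In the class $A$ itself, a stable map has one non-constant component, and
this is an isomorphism onto some $C\times\{\zeta_k\}\times\{\pt\}$. Let
$\dim Q=2m$. Along such a sphere
$$TP\cong\OO(2)\oplus\OO(-1)^{\oplus n}\oplus\OO^{\oplus m},$$
and the linearized Cauchy--Riemann operator is the Dolbeault operator of this
bundle. It is surjective. Hence the space of stable maps in class $A$ with
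three marked points is regular, and consists of $j$ copies of
$\overline{\mathcal M}_{0,3}(\CP^1,1)\times Q$ with the complex orientation.
The three evaluation maps send each copy with degree one onto $C^3\times Q$.

Put
$$x=\tilde D\cup[\Om]^m,\qquad y=z=\tilde D .$$
The restriction of $\Om$ to $C\times Q$ is $\om_Q$. Therefore
$$\GW_A(x,y,z)=j\,c^3\int_Q\om_Q^m\neq0 .$$
This number is the coefficient of $T^{\eps c}$ in $\langle x,y,z\rangle_0$.
But $D^2=0$, so the pairwise products of $x$, $y$ and $z$ restrict to zero on
$M$. Proposition \ref{prop:vanish} gives $\langle x,y,z\rangle_0=0$. This
contradiction proves Theorem \ref{thm:A}.\qed

\section{The Proof of Theorem \ref{thm:B} and its corollaries}\label{sec:B}

We begin with the estimate in Hofer's metric. A submanifold $Y$ is
\emph{nowhere coisotropic} if $(T_xY)^\om\not\subset T_xY$ for all $x\in Y$.
The next lemma is close to results of Usher \cite{Us}; we include the short
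proof.

\begin{lemma}\label{lem:approx}
Let $Y$ be a compact nowhere coisotropic submanifold without boundary of a
closed symplectic manifold $M$. For all $f\in\Ham(M)$ and $\eps>0$ there is
$f'\in\Ham(M)$, equal to the identity near $Y$, with $d(f,f')\leq\eps$.
\end{lemma}

\begin{proof}
We claim that each $x\in M$ lies in an open ball $B_x$ with the following
property. There are Hamiltonian diffeomorphisms $g$ of arbitrarily small
Hofer norm such that $g(Y)\cap\overline{B_x}=\emptyset$.

If $x\notin Y$, take a small ball and $g=\id$. If $x\in Y$, choose
$v\in(T_xY)^\om$ outside $T_xY$. The covector $\om(v,\cdot)$ vanishes on
$T_xY$. So there is a function $H$ that vanishes on $Y$ and has $X_H(x)=v$.
For some small $t>0$ we have $x\notin\phi_H^t(Y)$. Choose $B_x$ with closure
disjoint from $\phi_H^t(Y)$. Let $\chi:\R\to\R$ be a smooth function equal to
the identity near $0$. The flows of $H$ and $\chi\circ H$ agree on $\{H=0\}$,
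which contains $Y$. So $g=\phi^t_{\chi\circ H}$ maps $Y$ to $\phi_H^t(Y)$,
while $\|g\|\leq2t\sup|\chi|$ is as small as we please. This proves the
claim.

By Banyaga's fragmentation lemma \cite{Ba} we can write $f=f_1\cdots f_k$,
where each $f_l$ is Hamiltonian and supported in one of the balls, say
$B_{x_l}$. Choose $g_l$ as in the claim with $\|g_l\|\leq\eps/2k$. Then
$f_l'=g_l^{-1}f_lg_l$ is the identity near $Y$, and
$d(f_l,f_l')\leq2\|g_l\|$. By bi-invariance, $f'=f_1'\cdots f_k'$ satisfies
$d(f,f')\leq\eps$.
\end{proof}

\begin{prop}\label{prop:bounded}
Let $V(s)\times Q$ be symplectically embedded with codimension zero in a
closed symplectic manifold $M$, and let $h$ be an $s$-profile. Then
$R(\Theta_h)\leq2s$.
\end{prop}

\begin{proof}
The symplectic orthogonal of $Y=S\times Q$ is that of $S$ in $V$. It has
dimension $2n-2>2$, so $Y$ is nowhere coisotropic.

Given $f\in\Ham(M)$ and $\eps>0$, take $f'$ from Lemma \ref{lem:approx}. It
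is the identity on $V(\tilde s)\times Q$ for some $\tilde s\leq s$. Let
$\tilde h$ be an $\tilde s$-profile. Then $\Theta_{\tilde h}$ commutes with
$f'$. By (\ref{eq:profiles}), $\Theta_h=g\,\Theta_{\tilde h}$ with
$g\in\Ham(M)$ and $\|g\|\leq s$. Therefore
$$d(\Theta_hf\Theta_h^{-1},f)\leq d(\Theta_hf'\Theta_h^{-1},f')+2\eps
=d(gf'g^{-1},f')+2\eps\leq2s+2\eps .$$
Now let $\eps\to0$.
\end{proof}

Next we need manifolds to which Theorem \ref{thm:A} applies.

\begin{lemma}\label{lem:N}
For every $n\geq3$ there are a projective manifold $N$ of complex dimension
$n$, a K\"ahler form $\om$ on $N$, and a symplectic embedding $V(s)\subset N$
for some $s>0$, that satisfy the hypotheses of Theorem \ref{thm:A} with $Q$ a
point.
\end{lemma}

\begin{proof}
Let $E$ be an abelian variety of dimension $n$ with a very ample line bundle
$\mathcal L$. Choose generic sections $s_0,\dots,s_n$ of $\mathcal L$ and put
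$$N=\Bigl\{(e,[t_0:t_1])\in E\times\CP^1\ :\
\sum_{k=0}^ns_k(e)\,t_0^{n-k}t_1^k=0\Bigr\}.$$
This is a smooth ample hypersurface, by Bertini's theorem. The $n+1$ sections
have no common zero, so the projection $p:N\to E$ is finite. Hence
$p^*\mathcal L$ is ample, and its first Chern class contains a K\"ahler form
$\om$. Since $\pi_2(E)=0$, this form vanishes on $\pi_2(N)$.

Let $D$ be the pullback of the generator of $H^2(\CP^1)$. Then $D^2=0$. By
the Lefschetz hyperplane theorem, restriction from $E\times\CP^1$ to $N$ is
bijective on $H^1$ and injective on $H^3$. So multiplication by $D$ is
injective on $H^1(N)$. The same theorem shows that $\pi_2(N)$ is generated by
a class $A$ with $D\cdot A=1$. By adjunction $c_1(N)=(2-n)D-[\om]$, so
$c_1(N)\cdot A=2-n$.

We use Gromov's $h$-principle \cite[Chapter 12]{EM} in the following form. An
embedding of a closed manifold of dimension less than $n$ into $N$ is
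isotopic to an isotropic one, provided that it pulls $[\om]$ back to zero and
that its differential is homotopic through injective bundle maps to an
isotropic one. Represent $A$ by an embedded sphere, by general position. The
Stiefel manifold of complex $2$-frames in $\C^n$ is $2$-connected, so there
is an injective complex bundle map $TS^2\otimes\C\to TN$ over it. Taking it
unitary and restricting to $TS^2$ gives an isotropic one. The Stiefel
manifold of real $2$-frames in $\R^{2n}$ is $2$-connected too, so this map is
homotopic to the differential through injective maps. Hence $A$ is
represented by an embedded isotropic sphere.

The symplectic normal bundle of this sphere has rank $2n-4$ and Chern number
$2-n$. By Lemma \ref{lem:model} the same is true of $S\subset V$, so the two
bundles are isomorphic. Weinstein's isotropic neighborhood theorem \cite{We}
gives a symplectic embedding $V(s)\subset N$ in which $S$ represents $A$.
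\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:B}.}
Take $N$, $\om$ and $s$ from Lemma \ref{lem:N}. Fix $0<s_0<s$ and an
$s$-profile $h_1$ that is constant near $[0,s_0]$. Let $\theta$ be the twist
$\theta_{h_1}$, extended to $N$ by the identity. Define
$$M=(N\times\R\times\R/\Z)\big/\bigl((z,u+1,v)\sim(\theta z,u,v)\bigr),
\qquad \om_M=\om+du\wedge dv,$$
and
$$\psi^t(z,u,v)=(z,u+t,v).$$
The $\psi^t$ form a one-parameter subgroup of $\Symp_0(M)$. The map
$\psi=\psi^1$ acts by $\theta$ on each fiber of $M\to T^2$.

We check the hypotheses of Theorem \ref{thm:A} for $M$. Since $\pi_2(M)$ is
carried by a fiber, $\om_M$ vanishes on it. Since $\theta$ is the identity
near $V(s_0)$, the manifold $M$ contains $V(s_0)\times T^2$ with its product
form. The smooth isotopy of Lemma \ref{lem:holonomy} gives a diffeomorphism
$M\cong N\times T^2$ that is the identity on one fiber and outside
$V(s)\times T^2$. By the K\"unneth formula, the pullback of $D$ to $M$
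satisfies (1), (2) and (3). So Theorem \ref{thm:A} applies with $Q=T^2$.

Under this diffeomorphism $\om_M$ agrees with the K\"ahler form
$\om+du\wedge dv$ of $N\times T^2$ outside $V(s)\times T^2$. The compactly
supported $H^2$ of the interior of $V(s)\times T^2$ is
$H_{2n}(S^2\times T^2)=0$. Hence the two forms are cohomologous, which is the
last assertion of the theorem.

Let $h$ be an $s_0$-profile. The function $(h_1-h)(r)$, extended by a
constant, is a $\theta$-invariant function on $N$, and so defines a function
on $M$. By (\ref{eq:profiles}) its time-one map is $\psi\Theta_h^{-1}$. Thus
\begin{equation}\label{eq:psi}
\psi\,\Theta_h^{-1}\in\Ham(M).
\end{equation}
Theorem \ref{thm:A} now shows that $\psi^j$ is not Hamiltonian for any
integer $j\neq0$. Proposition \ref{prop:bounded} and (\ref{eq:R}) show that
$\psi^j$ is bounded for every integer $j$.

It remains to see that $\psi^t$ is unbounded for $t\notin\Z$. It then follows
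from (\ref{eq:R}) that $\psi^t$ is not Hamiltonian. Choose a smooth function
$k$ on $\R/\Z$ such that
$$H(u)=k(u-t)-k(u)$$
is not constant. For $a>0$ let $f_a$ be the time-one map of $ak(u)$. Then
$\psi^tf_a\psi^{-t}f_a^{-1}$ is the time-one map of $aH(u)$. The flow of $aH$
translates the coordinate $v$, so none of its non-constant closed orbits is
contractible. Its linearization at a critical point is a shear, which has no
non-constant closed orbits. When the symplectic form vanishes on $\pi_2$, an
autonomous path with these two properties minimizes Hofer length among all
paths with the same endpoints \cite[Section 1.2]{Mc02}. Consequently
$$d(\psi^tf_a\psi^{-t},f_a)=a\osc H\longrightarrow\infty
\qquad\text{as }a\to\infty .$$
This proves Theorem \ref{thm:B}.\qed

\medskip
\noindent\emph{Proof of Corollary \ref{cor:C}.}
Choose numbers $s_k\leq s_0$ tending to zero and $s_k$-profiles $\tilde h_k$.
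Put $\phi_k=\psi\,\Theta_{\tilde h_k}^{-1}$. By (\ref{eq:psi}) these maps are
Hamiltonian, and $\phi_k=\psi$ outside $V(s_k)\times T^2$. By
(\ref{eq:profiles}) we have $d(\phi_k,\phi_l)\leq\max(s_k,s_l)$. Finally,
Proposition \ref{prop:bounded} gives
$$\sup_fd(\phi_kf\phi_k^{-1},\psi f\psi^{-1})=R(\phi_k^{-1}\psi)
=R(\Theta_{\tilde h_k})\leq2s_k .$$
This tends to zero.\qed

\medskip
\noindent\emph{Proof of Corollary \ref{cor:D}.}
For the first assertion take $\Theta_h$ on the manifold $N$ of Lemma
\ref{lem:N}, and apply Proposition \ref{prop:bounded}, Lemma
\ref{lem:holonomy} and Theorem \ref{thm:A}.

For the second, suppose that $\theta_h^j$ is joined to the identity by a
compactly supported symplectic isotopy of $V$. Since
$H^1_c(V)\cong H_{2n-1}(V)=0$, the isotopy is generated by a compactly
supported Hamiltonian. Conjugating by the flow of $L$ moves its support into
the interior of the set $V(s)\subset N$, and replaces $h$ by an $s$-profile.
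Theorem \ref{thm:A} then forces $j=0$.\qed

\smallskip
\begin{center}
\textsc{Concluding Remarks}
\end{center}
\smallskip

The construction leaves the bounded isometry conjecture open in dimensions
four and six. The mapping torus costs two dimensions, and for $n=2$ the
sphere $S$ is Lagrangian, so that Lemma \ref{lem:approx} no longer applies.

The flux of the path $\{\psi^t\}_{0\leq t\leq1}$ is $[dv]$. By Theorem
\ref{thm:B} no nonzero multiple of this class lies in the flux group of
$\om_M$. For the cohomologous K\"ahler form on $N\times T^2$ it is the flux
of a loop of translations. So the obstruction is symplectic and not
topological. This suggests a corrected form of the conjecture. Is the flux of
a symplectic path ending at a bounded diffeomorphism always the flux of some
loop of diffeomorphisms? We do not claim that the sequence in Corollary
\ref{cor:C} converges uniformly on $M$, and the example does not decide the
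$C^0$ flux conjecture.

\begin{thebibliography}{99}

\bibitem{Ba} A. Banyaga, \emph{Sur la structure du groupe des
diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math.
Helv. \textbf{53} (1978).

\bibitem{BP} M. Bialy and L. Polterovich, \emph{Geodesics of Hofer's metric
on the group of Hamiltonian diffeomorphisms}, Duke Math. J. \textbf{76}
(1994).

\bibitem{BJ} P. Biran and Y. Jerby, \emph{The symplectic topology of
projective manifolds with small dual}, Int. Math. Res. Not. (2013).

\bibitem{CP} C. Campos-Apanco and A. Pedroza, \emph{Bounded symplectic
diffeomorphisms and split flux groups}, Proc. Amer. Math. Soc. \textbf{140}
(2012).

\bibitem{CDK} R. Chiang, F. Ding and O. van Koert, \emph{Open books for
Boothby--Wang bundles, fibered Dehn twists and the mean Euler
characteristic}, J. Symplectic Geom. \textbf{12} (2014).

\bibitem{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the
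$h$-principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem{FO} K. Fukaya and K. Ono, \emph{Arnold conjecture and
Gromov--Witten invariant}, Topology \textbf{38} (1999).

\bibitem{Go} R. Gompf, \emph{Symplectically aspherical manifolds with
nontrivial $\pi_2$}, Math. Res. Lett. \textbf{5} (1998).

\bibitem{Han} Z. Han, \emph{The bounded isometry conjecture for the
Kodaira--Thurston manifold and 4-torus}, Israel J. Math. \textbf{176} (2010).

\bibitem{Ho} H. Hofer, \emph{On the topological properties of symplectic
maps}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990).

\bibitem{Kr} P. Kronheimer, \emph{Some non-trivial families of symplectic
structures}, preprint, 1998.

\bibitem{LM1} F. Lalonde and D. McDuff, \emph{The geometry of symplectic
energy}, Ann. of Math. \textbf{141} (1995).

\bibitem{LM2} F. Lalonde and D. McDuff, \emph{Hofer's $L^\infty$-geometry:
energy and stability of Hamiltonian flows, I and II}, Invent. Math.
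\textbf{122} (1995).

\bibitem{LMP} F. Lalonde, D. McDuff and L. Polterovich, \emph{Topological
rigidity of Hamiltonian loops and quantum homology}, Invent. Math.
\textbf{135} (1999).

\bibitem{LPe} F. Lalonde and C. Pestieau, \emph{Stabilisation of symplectic
inequalities and applications}, Amer. Math. Soc. Transl. Ser. 2 \textbf{196}
(1999).

\bibitem{LP} F. Lalonde and L. Polterovich, \emph{Symplectic diffeomorphisms
as isometries of Hofer's norm}, Topology \textbf{36} (1997).

\bibitem{LS} F. Laudenbach and J.-C. Sikorav, \emph{Hamiltonian disjunction
and limits of Lagrangian submanifolds}, Int. Math. Res. Not. (1994).

\bibitem{LT} J. Li and G. Tian, \emph{Virtual moduli cycles and
Gromov--Witten invariants of general symplectic manifolds}, in Topics in
symplectic 4-manifolds, International Press, 1998.

\bibitem{Mc87} D. McDuff, \emph{Examples of symplectic structures}, Invent.
Math. \textbf{89} (1987).

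\bibitem{Mc00} D. McDuff, \emph{Quantum homology of fibrations over $S^2$},
Internat. J. Math. \textbf{11} (2000).

\bibitem{Mc02} D. McDuff, \emph{Geometric variants of the Hofer norm},
J. Symplectic Geom. \textbf{1} (2002); revised version arXiv:math/0103089.

\bibitem{MS} D. McDuff and D. Salamon, \emph{Introduction to symplectic
topology}, third edition, Oxford University Press, 2017.

\bibitem{Oh} Y.-G. Oh, \emph{Spectral invariants, analysis of the Floer
moduli space, and geometry of the Hamiltonian diffeomorphism group}, Duke
Math. J. \textbf{130} (2005).

\bibitem{Se97} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and
invertibles in quantum homology rings}, Geom. Funct. Anal. \textbf{7} (1997).

\bibitem{Se08} P. Seidel, \emph{Lectures on four-dimensional Dehn twists},
Lecture Notes in Math. 1938, Springer, 2008.

\bibitem{Se14} P. Seidel, \emph{Abstract analogues of flux as symplectic
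invariants}, M\'em. Soc. Math. Fr. \textbf{137} (2014).

\bibitem{Sp} P. Spaeth, \emph{Length minimizing paths in the Hamiltonian
diffeomorphism group}, J. Symplectic Geom. \textbf{6} (2008).

\bibitem{Us} M. Usher, \emph{Submanifolds and the Hofer norm}, J. Eur. Math.
Soc. \textbf{16} (2014).

\bibitem{We} A. Weinstein, \emph{Lectures on symplectic manifolds}, CBMS
Regional Conf. Ser. in Math. 29, Amer. Math. Soc., 1977.

\end{thebibliography}
\end{document}
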